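\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\qed{{\hfill $\Box$}}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large \bf On the Realization of Tube Hypersurfaces:
\vspace{0.3cm}\\
$SL_2(\CC)$ is a Domain in $\CC^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation} \small \sl We study tube hypersurfaces in a complex Lie group of dimension $n$, i.e. real hypersurfaces invariant under a real form of the group, and ask whether they can be realized in $\CC^n$. Our main result is that the whole group $SL_2(\CC)$ is biholomorphic to a domain in $\CC^3$. Thus a single map realizes in $\CC^3$ all tube hypersurfaces of this group, compact or not. Among them are the homogeneous hypersurfaces of Morimoto and Nagano, which Fang recently embedded one at a time. We also show that for every $m$ each relatively compact domain in $SL_m(\CC)$ is biholomorphic to a domain in $\CC^{m^2-1}$. Finally, for $n\ne 7$ we determine all compact homogeneous real hypersurfaces in $\CC^n$, with no assumption on the fundamental group.
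\end{quotation}

\section{Introduction}

Let $G$ be a connected complex Lie group of dimension $n\ge 2$, and let $K\subset G$ be a closed real form. A connected smooth real hypersurface $M\subset G$ will be called a {\it tube}\, if it is invariant under left translations by $K$. Such a hypersurface is the preimage of a hypersurface $B\subset K\backslash G$, its {\it base}. For $G=\CC^n$ and $K=i\RR^n$ one obtains the classical tubes $B+i\RR^n$. For $G=(\CC^*)^n$ and $K$ the compact torus one obtains Reinhardt hypersurfaces.

In these two cases a tube lies in $\CC^n$ by definition, and the basic problem is to count the tubes that realize a given CR-structure. For the sphere there are finitely many affine classes \cite{DY}. Isaev \cite{I1} showed that for most signatures a Levi non-degenerate quadric has uncountably many, obtained from it by explicit polynomial automorphisms, and Fels and Kaup \cite{FK} related these tubes to commutative algebras. For a semisimple group another question comes before any such count: {\it can a tube in $G$ be realized as a hypersurface in $\CC^n$ at all?}

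The first example is well known. Consider the affine quadric
$$
Q^n:=\{z\in\CC^{n+1}: z_1^2+\dots+z_{n+1}^2=1\},
$$
and for $t>1$ set
$$
M_t^n:=\{z\in Q^n:|z|^2=t\},\qquad D_t^n:=\{z\in Q^n:|z|^2<t\},
$$
where $|z|$ is the Euclidean norm. We identify $Q^3$ with $SL_2(\CC)$ by the formula
\begin{equation}
g=\begin{pmatrix}a&b\\ c&d\end{pmatrix}
=\begin{pmatrix}z_1+iz_2&z_3+iz_4\\ -z_3+iz_4&z_1-iz_2\end{pmatrix}.\label{ident}
\end{equation}
Then $|a|^2+|b|^2+|c|^2+|d|^2=2|z|^2$, and the real sphere $S^3\subset Q^3$ becomes $SU_2$. The hypersurfaces $M_t^3$ are the tubes whose bases are concentric spheres in the hyperbolic space $SU_2\backslash SL_2(\CC)$. They are homogeneous, non-spherical and pairwise CR-non-equivalent (see \cite[Example 13.9]{KZ} and \cite[Section 2]{I2}). Here a hypersurface is called {\it homogeneous}\, if a connected Lie group acts on it smoothly and transitively by CR-automorphisms.

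In 1963 Morimoto and Nagano \cite{MN} proved that a compact simply-connected homogeneous real-analytic hypersurface in $\CC^n$ is CR-equivalent either to the sphere or to some $M_t^n$ with $n=3,7$. They left open which of the $M_t^n$ actually occur. For $n\ge 2$ the sphere $S^n$ has a totally real embedding in $\CC^n$ only if $n=3$ (see \cite{SZ}, \cite[Section 2]{I2}), and Isaev \cite{I2} deduced that no $M_t^7$ occurs. Starting from the totally real embedding of $S^3$ found by Ahern and Rudin \cite{AR}, he realized $M_t^3$ in $\CC^3$ for $t<1+10^{-6}$ in \cite{I2}, for $t<\sqrt{(2+\sqrt2)/3}$ in \cite{I3}, and for $t<\sqrt5/2$ in \cite{I4}. Recently Fang \cite{Fa} completed the classification. For each $t>1$ he constructed an entire map, depending on $t$, that embeds $M_t^3$ in $\CC^3$.

A real-analytic CR-embedding of $M_t^3$ in $\CC^3$ extends to an embedding of $D_t^3$ (see \cite{I2}), so Fang's theorem says that every relatively compact domain in $SL_2(\CC)$ fits into $\CC^3$. This does not settle the question for the group itself, or for tubes with unbounded base. Indeed, a complex manifold exhausted by biholomorphic copies of the ball may have no non-constant holomorphic functions at all \cite{BF}. Our main result removes the compactness restriction.

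\begin{theorem}\label{theorem1}\sl The group $SL_2(\CC)$ is biholomorphic to a domain in $\CC^3$. Consequently, for $n\ge 2$ the quadric $Q^n$ is biholomorphic to a domain in $\CC^n$ if and only if $n=3$.
\end{theorem}

\noindent Thus $\CC^3$ contains a domain on which a simple complex Lie group acts holomorphically and simply transitively. This domain is the disjoint union of a totally real sphere and of copies of all the hypersurfaces $M_t^3$. It also contains, as closed hypersurfaces, copies of all closed tubes in $SL_2(\CC)$, for both real forms $SU_2$ and $SL_2(\RR)$.

Theorem \ref{theorem1} is proved in Section \ref{prooftheorem1} by composing two maps. The first is an explicit map $F_N:SL_2(\CC)\to\CC^3$, which is not injective but whose fibers are easy to describe. It grows out of the polynomial maps of \cite{AR}, \cite{I4}. It already yields Fang's theorem, which was also proved by means of explicit entire maps, and we claim no priority for this step. The second map is the main new ingredient. It embeds $SL_2(\CC)$ into a small part of itself, namely into the union of a bounded set and a cone, and on such a set $F_N$ is injective for large $N$.

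For groups of higher rank we obtain the following result.

\begin{theorem}\label{theorem2}\sl For every $m\ge 2$, each relatively compact domain in $SL_m(\CC)$ is biholomorphic to a domain in $\CC^{m^2-1}$. In particular, every compact $SU_m$-invariant tube in $SL_m(\CC)$ is CR-equivalent to a hypersurface in $\CC^{m^2-1}$.
\end{theorem}

\noindent For $m=2$ this is Fang's theorem, and for $m\ge 3$ it appears to be new. The proof is given in Section \ref{prooftheorem2}.

In Section \ref{prooftheorem3} we drop the assumption of simple connectivity made in \cite{MN}, \cite{Fa}. Let $R_t^n:=M_t^n/\{\pm1\}$.

\begin{theorem}\label{theorem3}\sl Let $M\subset\CC^n$, $n\ge 2$, be a compact connected homogeneous real hypersurface. Then:
\vspace{0.1cm}

(i) if $n\ne 3,7$, then $M$ is CR-equivalent to $S^{2n-1}$;

(ii) if $n=3$, then $M$ is CR-equivalent to exactly one of $S^5$, $M_t^3$, $R_t^3$, $t>1$, and each of these manifolds occurs;

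(iii) if $n=7$, then $M$ is CR-equivalent to $S^{13}$ or to some $R_t^7$.
\end{theorem}

\noindent The list of candidates is obtained by standard arguments (cf. \cite{MN}, \cite{AHR}); the new assertion is that every $R_t^3$ occurs. Two questions are not answered here. We do not determine which $R_t^7$ embed in $\CC^7$, and we do not know whether the whole group $SL_m(\CC)$ embeds in $\CC^{m^2-1}$ for $m\ge3$.

Throughout the paper we use the fact that an injective holomorphic map between complex manifolds of the same dimension is biholomorphic onto its image, which is open.

\section{Proof of Theorem \ref{theorem1}}\label{prooftheorem1}

The second statement of the theorem follows from the first, since for $n\ne 3$ the sphere $S^n\subset Q^n$ has no totally real embedding in $\CC^n$. We therefore have to construct an injective holomorphic map $SL_2(\CC)\to\CC^3$.

We identify the space of all complex $2\times2$ matrices with $\CC^4$. The entries of $g$ are denoted by $a,b,c,d$ as in (\ref{ident}), and those of $g'$ by $a',b',c',d'$. On $SL_2(\CC)$ set
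$$
s:=ad=1+bc.
$$
The function
$$
E(s):=\frac{e^{2\pi is}-1}{s(s-1)}
$$
is entire, with $E(0)=-2\pi i$ and $E(1)=2\pi i$. For $N>0$ define
\begin{equation}
F_N:SL_2(\CC)\to\CC^3,\qquad F_N(g):=\left(e^{Ns}a,\; e^{-Ns}b,\; cd\,E(s)\right).\label{mapF}
\end{equation}
The maps of \cite{AR}, \cite{I4} have the form $(a,b,cd\,p(s))$, where $p$ is a polynomial. The purpose of the factors $e^{\pm Ns}$ in (\ref{mapF}) is to move the points of each fiber far apart.

\begin{lemma}\label{fibers}\sl Let $g,g'\in SL_2(\CC)$ be distinct points with $F_N(g)=F_N(g')$. Then, possibly after interchanging $g$ and $g'$, there is an integer $k\ge1$ such that for $\lambda:=e^{Nk}$ one has
\begin{equation}
a=\lambda a',\qquad b'=\lambda b,\qquad ad'-b'c=(k+1)\lambda.\label{collision}
\end{equation}
\end{lemma}

\noindent{\bf Proof:} Since $abcd=s(s-1)$, the product of the three components of $F_N(g)$ equals $e^{2\pi is}-1$. Hence $k:=s'-s$ is an integer, where $s':=a'd'$, and we may assume that $k\ge0$. The first two components give $a=\lambda a'$ and $b'=\lambda b$. Therefore
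$$
ad'-b'c=\lambda(a'd'-bc)=\lambda(s'-s+1)=(k+1)\lambda.
$$

It remains to exclude $k=0$. In this case $a=a'$, $b=b'$, and
\begin{equation}
ad=ad',\qquad bc=bc',\qquad cd\,E(s)=c'd'E(s).\label{kzero}
\end{equation}
If $ab\ne0$, then $g=g'$ by the first two equations. If $a=0$, then $s=0$ and $bc=-1$, so $c=c'\ne0$. Since $E(0)\ne0$, the last equation in (\ref{kzero}) gives $d=d'$. If $b=0$, then $s=1$ and $d=d'\ne0$. Since $E(1)\ne0$, we get $c=c'$. In each case $g=g'$, which is a contradiction.\qed
\vspace{0.5cm}

For a matrix $g$ and a number $w\in\CC$ we write
$$
\|g\|:=\max\{|a|,|b|,|c|,|d|\},\qquad \langle w\rangle:=\max\{2,|w|\}.
$$
Consider the set of matrices whose size is controlled by each entry of the first row:
$$
{\mathcal E}:=\left\{g\in SL_2(\CC):\ \|g\|\le48\langle a\rangle,\ \ \|g\|\le48\langle b\rangle\right\}.
$$

\begin{lemma}\label{injective}\sl The map $F_{10}$ is injective on ${\mathcal E}$.
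\end{lemma}

\noindent{\bf Proof:} Otherwise there are $g,g'\in{\mathcal E}$ satisfying (\ref{collision}) with $\lambda\ge e^{10}$. Let $\mu:=\max\{\|g\|,\|g'\|\}$. Then $|a'|\le\mu/\lambda$ and $|b|\le\mu/\lambda$. From $\|g'\|\le48\langle a'\rangle$ and $\|g\|\le48\langle b\rangle$ we obtain
$$
\mu\le\max\left\{96,\ 48\mu/\lambda\right\}.
$$
As $\lambda>48$, it follows that $\mu\le96$. The last identity in (\ref{collision}) now gives $2\lambda\le2\mu^2$, so that $e^{10}\le96^2=9216$. This is false.\qed
\vspace{0.5cm}

To finish the proof we will embed all of $SL_2(\CC)$ into ${\mathcal E}$. As in the classical construction of Fatou-Bieberbach domains (see \cite{RR}), the embedding will be the linearizing map of a polynomial automorphism at a repelling fixed point. We take an automorphism of the ambient space $\CC^4$ that multiplies the determinant by a constant. Its linearizing map then preserves the determinant, and so restricts to $SL_2(\CC)$. The difficulty is to control the image using only automorphisms of this kind.

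Define
$$
T_1(g):=g\begin{pmatrix}1&0\\ d^{4}&1\end{pmatrix},\quad
T_2(g):=\begin{pmatrix}1&c^{9}\\ 0&1\end{pmatrix}g,\quad
T_3(g):=g\begin{pmatrix}1&0\\ b^{91}&1\end{pmatrix},
$$
where in each formula $b,c,d$ are entries of the argument $g$. The maps $T_1$, $T_3$ do not change $b$ and $d$, and $T_2$ does not change $c$ and $d$. Hence each $T_j$ is a polynomial automorphism of $\CC^4$. It preserves the determinant and is tangent to the identity at the origin. Further, set
$$
\Lambda(g):=2\begin{pmatrix}d&b\\ c&a\end{pmatrix},\qquad P:=\Lambda\circ T_3\circ T_2\circ T_1.
$$
Then $P$ is a polynomial automorphism of $\CC^4$, and
\begin{equation}
P(0)=0,\qquad P'(0)=\Lambda,\qquad \det P(g)=\det\Lambda(g)=4\det g.\label{propP}
\end{equation}
Let
$$
{\mathcal D}:=\left\{g\in\CC^4:\ \|g\|\le6\langle d\rangle\right\}.
$$

\begin{lemma}\label{invariant}\sl If $g\in{\mathcal D}$ and $|\det g|\le1$, then $P(g)\in{\mathcal D}$.
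\end{lemma}

\noindent{\bf Proof:} Let $g_1:=T_1(g)$, $g_2:=T_2(g_1)$, $g_3:=T_3(g_2)$. Then
$$
g_1=\begin{pmatrix}a_1&b\\ c_1&d\end{pmatrix},\qquad
g_2=\begin{pmatrix}a_2&b_2\\ c_1&d\end{pmatrix},\qquad
g_3=\begin{pmatrix}a_3&b_2\\ c_3&d\end{pmatrix},
$$
where
$$
\begin{array}{lll}
a_1=a+bd^{4},\quad & a_2=a_1+c_1^{10},\quad & a_3=a_2+b_2^{92},\\[0.15cm]
c_1=c+d^{5}, & b_2=b+c_1^{9}d, & c_3=c_1+b_2^{91}d.
\end{array}
$$
Set $\delta:=\langle d\rangle$. Since $\delta\ge2$, we have the crude bounds
\begin{equation}
\|g\|\le6\delta\le\delta^4,\qquad \|g_1\|\le\delta^4+\delta^8\le\delta^9,\qquad \|g_2\|\le\delta^9+\delta^{90}\le\delta^{91}.\label{crude}
\end{equation}
We will repeatedly use the following consequence of the triangle inequality, valid for any integer $l\ge1$:
\begin{equation}
|w|\ge2,\quad |u|\le|w|^l,\quad |v|\ge|w|^{l+1}\quad\Longrightarrow\quad|u+v|\ge|w|.\label{triangle}
\end{equation}

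Suppose that $|d|\ge2$. Then $\delta=|d|$, and (\ref{crude}), (\ref{triangle}) with $l=4$ give $|c_1|\ge|d|$. Hence $|c_1^9d|\ge|d|^{10}$, and in the same way $|b_2|\ge|d|$. Thus, for all values of $d$,
\begin{equation}
\delta\le\langle c_1\rangle,\qquad\delta\le\langle b_2\rangle.\label{first}
\end{equation}
If $|c_1|\ge2$, then $|a_1|\le\delta^9\le|c_1|^9$ by (\ref{crude}), (\ref{first}), so (\ref{triangle}) gives $|a_2|\ge|c_1|$. Similarly, if $|b_2|\ge2$, then $|a_2|\le\delta^{91}\le|b_2|^{91}$, so $|a_3|\ge|b_2|$. Thus in all cases
\begin{equation}
\langle c_1\rangle\le\langle a_2\rangle,\qquad\langle b_2\rangle\le\langle a_3\rangle.\label{second}
\end{equation}
In particular, the entries $a_3$, $b_2$, $d$ of $g_3$ do not exceed $\langle a_3\rangle$ in modulus.

It remains to estimate $c_3$. Assume first that $|b_2|\ge1$. Then $|d|\le\langle b_2\rangle\le2|b_2|$ by (\ref{first}). Since $a_3d-b_2c_3=\det g$, we obtain
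$$
|c_3|\le\frac{|a_3||d|+1}{|b_2|}\le2|a_3|+1\le3\langle a_3\rangle.
$$
Assume now that $|b_2|<1$. Then $|d|\le2$ by (\ref{first}), so $|c_3|\le|c_1|+2$. Also, $|a_2|\le|a_3|+1$. Using (\ref{second}) we obtain
$$
|c_3|\le\langle a_2\rangle+2\le\langle a_3\rangle+3\le3\langle a_3\rangle.
$$

We have shown that $\|g_3\|\le3\langle a_3\rangle$. The lower right entry of $P(g)=\Lambda(g_3)$ is $2a_3$, and
$$
\|P(g)\|=2\|g_3\|\le6\langle a_3\rangle\le6\langle2a_3\rangle.
$$
Hence $P(g)\in{\mathcal D}$.\qed

\begin{lemma}\label{self}\sl There is an injective holomorphic map $\Psi:\CC^4\to\CC^4$ such that $\det\Psi(g)=\det g$ for all $g$, and $\Psi(SL_2(\CC))\subset{\mathcal D}$.
\end{lemma}

\noindent{\bf Proof:} The linear map $\Lambda$ is diagonalizable with eigenvalues $\pm2$. Thus all its eigenvalues have modulus greater than 1, and none of them is a product of two or more eigenvalues. By Poincar\'e's linearization theorem (see e.g. \cite[Section 9]{RR}, applied to $P^{-1}$), there is a biholomorphic map $\Psi$ between neighborhoods of $0\in\CC^4$ with
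$$
\Psi(0)=0,\qquad\Psi'(0)=\hbox{id},\qquad P\circ\Psi=\Psi\circ\Lambda.
$$
We extend $\Psi$ to $\CC^4$ by setting $\Psi(g):=P^j(\Psi(\Lambda^{-j}g))$ for any sufficiently large $j$. The extension is well-defined, holomorphic, and satisfies the same functional equation. It is injective because $P$ and $\Lambda$ are injective and $\Psi$ is injective near $0$.

Fix $g\in\CC^4$ and set $h_j:=\Psi(\Lambda^{-j}g)$ for $j\ge0$. Then $h_0=\Psi(g)$, and $P(h_j)=h_{j-1}$ for $j\ge1$. Since $\|\Lambda^{-j}g\|=2^{-j}\|g\|$, we have $h_j=\Lambda^{-j}g+O(4^{-j})$ as $j\to\infty$. By (\ref{propP}),
$$
\det h_0=4^j\det h_j=4^j\left(4^{-j}\det g+O(8^{-j})\right).
$$
Letting $j\to\infty$, we obtain $\det\Psi(g)=\det g$.

Now let $\det g=1$. Then $\det h_j=4^{-j}$ for all $j\ge0$. The set ${\mathcal D}$ contains a neighborhood of the origin, so $h_j\in{\mathcal D}$ for large $j$. By Lemma \ref{invariant} and descending induction on $j$, we get $h_0\in{\mathcal D}$.\qed
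\vspace{0.5cm}

Finally, consider the linear automorphism of $\CC^4$ given by
$$
\kappa(g):=\begin{pmatrix}d&b+7d\\ c&a+7c\end{pmatrix}.
$$
It preserves the determinant. For $g\in{\mathcal D}$ we have $\|\kappa(g)\|\le48\langle d\rangle$. We also have $\langle d\rangle\le\langle b+7d\rangle$, because $|b|\le6|d|$ whenever $|d|\ge2$. Therefore $\kappa$ maps ${\mathcal D}\cap SL_2(\CC)$ into ${\mathcal E}$. By Lemmas \ref{injective} and \ref{self}, the holomorphic map
$$
F_{10}\circ\kappa\circ\Psi:\ SL_2(\CC)\to\CC^3
$$
is injective. This proves the theorem.\qed

\begin{remark}\label{bounded}\rm Lemma \ref{fibers} alone shows that $F_N$ is injective on $D_t^3$ for $t\le e^N$. Indeed, if $g,g'\in D_t^3$ satisfy (\ref{collision}), then
$$
2e^N\le|ad'-b'c|\le\sqrt{|a|^2+|c|^2}\,\sqrt{|b'|^2+|d'|^2}<2t.
$$
This recovers the theorem of \cite{Fa}, and we will use it in Section \ref{prooftheorem3}.
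\end{remark}

\begin{remark}\rm The embedding in Theorem \ref{theorem1} has to be transcendental (cf. \cite{I4}). A polynomial immersion $SL_2(\CC)\to\CC^3$ would pull back $dw_1\wedge dw_2\wedge dw_3$ to a non-zero constant multiple of the invariant holomorphic volume form, since regular functions without zeros on $SL_2(\CC)$ are constant. The former is exact, whereas the latter has non-zero integral over $SU_2$. Note also that the image of our embedding omits the cubic surface $\{w_1w_2w_3=-1\}$.
\end{remark}

\section{Proof of Theorem \ref{theorem2}}\label{prooftheorem2}

For $g=(g_{ij})\in SL_m(\CC)$ let $r_1,\dots,r_m$ be the rows of $g$, and let $\xi_j$ be the cofactor of the entry $g_{mj}$. The vector $\xi=(\xi_1,\dots,\xi_m)$ is non-zero and depends only on $r_1,\dots,r_{m-1}$. These $m-1$ rows form a basis of the hyperplane
$$
\xi^{\perp}:=\{\eta\in\CC^m:\xi_1\eta_1+\dots+\xi_m\eta_m=0\}.
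$$
For $j=1,\dots,m$ set
$$
s_j:=g_{mj}\xi_j,\qquad\sigma_j:=s_1+\dots+s_j,\qquad\sigma_0:=0,
$$
so that $\sigma_m=\det g=1$. Define holomorphic functions on $SL_m(\CC)$ by
$$
\eta_j:=g_{mj}\,e^{2\pi i\sigma_{j-1}}\,\frac{e^{2\pi is_j}-1}{s_j},\qquad j=1,\dots,m.
$$
Then
\begin{equation}
\xi_j\eta_j=e^{2\pi i\sigma_j}-e^{2\pi i\sigma_{j-1}}.\label{telescope}
\end{equation}
Summing over $j$ shows that $\eta\in\xi^{\perp}$. Hence $\eta=w_1r_1+\dots+w_{m-1}r_{m-1}$ for unique functions $w_i$, which are holomorphic by Cramer's rule. We obtain a holomorphic map
$$
H:SL_m(\CC)\to\CC^{m^2-1},\qquad H(g):=(r_1,\dots,r_{m-1},w_1,\dots,w_{m-1}).
$$
Below we write $s(g):=(s_1,\dots,s_m)$.

\begin{lemma}\label{fibersH}\sl If $H(g)=H(g')$ and $g\ne g'$, then $s(g')-s(g)$ is a non-zero element of $\ZZ^m$.
\end{lemma}

\noindent{\bf Proof:} The value $H(g)$ determines $\xi$ and $\eta$. By (\ref{telescope}) it determines all the numbers $e^{2\pi i\sigma_j}$, hence $s(g')-s(g)\in\ZZ^m$. It remains to check that $H(g)$ and $s(g)$ together determine the last row of $g$. If $\xi_j\ne0$, then $g_{mj}=s_j/\xi_j$. If $\xi_j=0$, then $s_j=0$, and $g_{mj}$ is found from $\eta_j=2\pi i\,e^{2\pi i\sigma_{j-1}}g_{mj}$.\qed
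\vspace{0.5cm}

Let $U\subset SL_m(\CC)$ be a relatively compact domain. Choose a positive integer $A$ such that on $U$ one has
$$
|s_j|\le A\ \ (j=1,\dots,m),\qquad e^{-A}\le|r_1|\le e^A.
$$
Consider the linear function $\ell(s):=\sum_{j=1}^m(5A)^js_j$. Let $\tau(g)$ be obtained from $g$ by multiplying the first row by $e^{\ell(s(g))}$ and the last row by $e^{-\ell(s(g))}$. This multiplies $\xi$ by $e^{\ell(s(g))}$, so $s(\tau(g))=s(g)$. It follows that $\tau$ is a biholomorphic map of $SL_m(\CC)$ onto itself.

We claim that $H\circ\tau$ is injective on $U$. Suppose that it takes equal values at distinct points $g,g'\in U$. By Lemma \ref{fibersH}, the vector $k:=s(g')-s(g)$ is integral and non-zero, and $|k_j|\le2A$ for all $j$. If $j$ is the smallest index with $k_j\ne0$, then the integer $\ell(k)$ is divisible by $(5A)^j$ but not by $(5A)^{j+1}$. Hence $|\ell(k)|\ge5A$. On the other hand, the first rows of $\tau(g)$ and $\tau(g')$ coincide. Thus the first rows of $g$ and $g'$ satisfy $r_1=e^{\ell(k)}r_1'$, which gives $|\ell(k)|\le2A$. This contradiction proves the theorem.\qed

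\section{Proof of Theorem \ref{theorem3}}\label{prooftheorem3}

We first show that all the manifolds in (ii) occur. For $M_t^3$ this follows from \cite{Fa} or from Theorem \ref{theorem1}. To embed $R_t^3$, choose $t'$ and $N$ with $t<t'<e^N$. In the notation of Section \ref{prooftheorem1}, set
$$
h:=g\begin{pmatrix}e^{Ns}&0\\ 0&e^{-Ns}\end{pmatrix},\qquad Z:=cd\,E(s),
$$
and let $\alpha\in\CC^2\setminus\{0\}$ be the first row of $h$. Then $F_N(g)=(\alpha,Z)$ and $F_N(-g)=(-\alpha,Z)$. For $\varepsilon\in\CC$ define
$$
G_{\varepsilon}(g):=h^{\sf T}\begin{pmatrix}1&0\\ 0&\varepsilon Z\end{pmatrix}h.
$$
This is a holomorphic map from $SL_2(\CC)/\{\pm1\}$ to the space of symmetric $2\times2$ matrices, which we identify with $\CC^3$. Since $\det h=1$, we have
\begin{equation}
\det G_{\varepsilon}=\varepsilon Z.\label{detG}
\end{equation}

Now, $G_0=\alpha^{\sf T}\alpha$, and $\alpha\mapsto\alpha^{\sf T}\alpha$ is an injective immersion of $(\CC^2\setminus\{0\})/\{\pm1\}$. By Remark \ref{bounded}, the pair $(G_0,Z)$ is therefore an injective immersion of $D^3_{e^N}/\{\pm1\}$ into $\CC^4$. Injective immersions of a compact manifold with boundary form an open set in the $C^1$-topology. Hence $(G_{\varepsilon},Z)$ is injective on $\overline{D^3_{t'}}/\{\pm1\}$ for all small $\varepsilon$. If in addition $\varepsilon\ne0$, then $G_{\varepsilon}$ determines $Z$ by (\ref{detG}), so $G_{\varepsilon}$ itself is injective there. It thus maps $R_t^3$ onto a CR-equivalent hypersurface in $\CC^3$.

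The manifold $M_t^3$ is simply-connected and is the universal cover of $R_t^3$. Since the $M_t^3$ are non-spherical and pairwise CR-non-equivalent, no two manifolds in (ii) are CR-equivalent.

It remains to show that there are no other possibilities. Let $D$ be the bounded domain with boundary $M$. The Levi form of $M$ is definite at a point farthest from the origin, hence everywhere, so $D$ is strongly pseudoconvex. If the group $\hbox{Aut}(D)$ is non-compact, then $D$ is biholomorphic to the ball by \cite{Wo}, \cite{R}, and $M$ is CR-equivalent to the sphere by Fefferman's extension theorem \cite{Fe}. Assume that $\hbox{Aut}(D)$ is compact, and let $K$ be its identity component. The transitive action on $M$ extends, by the Bochner-Hartogs theorem, to a smooth action on $\overline D$ by automorphisms of $D$. Its orbits near $M$ have dimension at least $2n-1$. Since $K$ is compact, it follows that $K$ has an orbit of codimension 1 in $D$.

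We need the following three facts.
\vspace{0.1cm}

(a) A Stein manifold $D$ on which a compact Lie group $K$ acts holomorphically is a $K$-invariant open subset of a Stein $K^{\CC}$-manifold $X$ with $X=K^{\CC}\cdot D$ (see \cite{H}).

(b) If all invariant holomorphic functions on a Stein $K^{\CC}$-manifold $X$ are constant, then $X\simeq K^{\CC}\times_{L^{\CC}}V$ for a closed subgroup $L\subset K$ and a complex $L$-module $V$ (see \cite{Sn}).

(c) The latter manifold is $K$-equivariantly diffeomorphic to $K\times_L({\mathfrak m}\oplus V)$, where ${\mathfrak m}$ is the isotropy module of $K/L$ (this is Mostow's fibration \cite{Mo}).
\vspace{0.1cm}

\noindent In our situation an invariant holomorphic function is constant on a real hypersurface, so (b) applies. The $L$-module ${\mathfrak m}\oplus V$ has real dimension at least $n\ge2$ and has an orbit of codimension 1. Hence $L$ acts transitively on its spheres. In particular the module is irreducible, and either ${\mathfrak m}=0$ or $V=0$. Moreover, $X/K$ is a half-line, and $D$ is the preimage of an interval. This interval contains the endpoint of the half-line, because a connected Stein manifold of dimension at least 2 has only one end. It is not the whole half-line, because $X$ has no non-constant bounded holomorphic functions.

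If ${\mathfrak m}=0$, then $D$ is a ball in $V$, contrary to the compactness of $\hbox{Aut}(D)$. Thus $V=0$, and $D\subset\CC^n$ contains $\Sigma:=K/L$ as a totally real submanifold of dimension $n$. Since $L$ acts transitively on the unit sphere of ${\mathfrak m}$, the space $\Sigma$ is two-point homogeneous. By \cite{Wa} it is a sphere or a projective space over the reals, the complex numbers, the quaternions or the octonions, with its standard metric.

The normal bundle of $\Sigma$ in $\CC^n$ is isomorphic to $T\Sigma$. Hence an orientable $\Sigma$ has zero Euler characteristic, which excludes the last three types. If $\Sigma=S^n$, then $n=3$, as recalled in the introduction. Let $\Sigma=\RR\PP^n$, and let $\gamma$ be the complexified tautological line bundle. The bundle $T\Sigma\otimes\CC$ is trivial, so $(n+1)(\gamma-1)=0$ in the complex $K$-theory of $\RR\PP^n$. The order of $\gamma-1$ is $2^{\lfloor n/2\rfloor}$ by \cite{Ad}, and for $n\ge2$ this divides $n+1$ only if $n=3$ or $n=7$.

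In the remaining cases $K$ acts on $\Sigma=S^n$ or $\Sigma=\RR\PP^n$ by isometries, so $K^{\CC}$ acts on $Q^n$ or $Q^n/\{\pm1\}$, respectively. We regard $Q^n/\{\pm1\}$ as the affine variety of matrices $zz^{\sf T}$, $z\in Q^n$. The $K^{\CC}$-orbit containing $\Sigma$ is open, since $\Sigma$ is totally real of dimension $n$. The points of $\Sigma$ have minimal norm, so by the Kempf-Ness theorem \cite{KN} this orbit is also closed, and its isotropy subgroup is $L^{\CC}$. Therefore $X$ is $Q^n$ or $Q^n/\{\pm1\}$, and $D$ is biholomorphic to $D_t^n$ or $D_t^n/\{\pm1\}$ for some $t>1$. Fefferman's theorem, which holds equally for strongly pseudoconvex domains in Stein manifolds, now shows that $M$ is CR-equivalent to one of $M_t^3$, $R_t^3$, $R_t^7$. This proves the theorem.\qed

\end{document}
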